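# One localized actuator controls planar Navier–Stokes and Boussinesq flows, and four suffice in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let ω be any nonempty open subset of $\mathbb T^2$. We construct an explicit smooth force, supported in ω and with divergence-free velocity component, whose amplitude alone controls the Boussinesq system. The system is approximately controllable, and exactly controllable in finite-dimensional projections, in any time. The force does not depend on the viscosity, the diffusivity or the buoyancy, each of which may vanish. On $\mathbb T^3$, four such forces suffice. The case of zero buoyancy answers Agrachev's question on localized degenerate forcing of the Navier–Stokes equations in both dimensions.

## 1. Introduction

On $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, $d\in\{2,3\}$, consider

$$
\begin{aligned}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla\mathsf p&=\theta\kappa+f+\sum_{j=1}^N\alpha_j(t)\xi_j(x),\qquad \operatorname{div}u=0,\\
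\partial_t\theta+u\cdot\nabla\theta-\tau\Delta\theta&=g+\sum_{j=1}^N\alpha_j(t)\eta_j(x).
\end{aligned}\tag{1}
$$

The buoyancy vector $\kappa\in\mathbb R^d$ and the forces $f,g$ are given. The *actuators* $E_j=(\xi_j,\eta_j)$ are fixed, and the scalar functions $\alpha_j$ are the controls. For $\kappa=0$ the first line is the Navier–Stokes system, or the Euler system if $\nu=0$.

Agrachev [1, Problem VII] asked whether the Navier–Stokes system on $\mathbb T^2$ or $\mathbb T^3$ can be controlled by a finite-dimensional space of divergence-free forces that are supported in a given open set and do not depend on $\nu$. He asked about both approximate controllability and controllability in finite-dimensional projections.

### Previous results

- **Finite-dimensional forces that are not localized.** Agrachev and Sarychev [2] proved controllability on $\mathbb T^2$ with four Fourier modes. Shirikyan [18] treated the Navier–Stokes system on $\mathbb T^3$, and Nersisyan [16] the Euler system.
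- **Localized forces that are not finite-dimensional.** These were treated by Coron [6], Coron and Fursikov [7], and Fursikov and Imanuvilov [10].
- **Intermediate results on $\mathbb T^2$.** Nersesyan and Rissel [14] controlled the Navier–Stokes system with finitely many coefficients multiplying time-dependent localized profiles, when ω contains two cuts of the torus. In [15] they controlled the Boussinesq system through the temperature alone, when ω contains a strip. Neither control space is finite-dimensional.
- **Forces that are both finite-dimensional and localized.** Rissel [17] proved approximate controllability of (1) for arbitrary ω when $d=2$, $\nu,\tau>0$ and $\kappa=(0,1)$. For general ω his number of actuators depends on ω and is not explicit, and his velocity actuators are not divergence-free. The velocity is steered through the buoyancy, so the proof does not apply to the Navier–Stokes system.

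To our knowledge, [17] is the strongest earlier result, and Agrachev's question has remained open in both dimensions.

### Results

Let $X^m$ be the space of zero-mean pairs $U=(u,\theta)\in H^m(\mathbb T^d;\mathbb R^d\times\mathbb R)$ with $\operatorname{div}u=0$, with norm $\|\cdot\|_m$. Let $X=\bigcap_mX^m$, with the $C^\infty$ topology. We work in either of two regimes, where $m$ is an integer:

- **(V)** $\nu,\tau>0$, $m\ge1$ and $(f,g)\in L^2(0,T;X^{m-1})$;
- **(G)** $\nu,\tau\ge0$, $m\ge3$ and $(f,g)\in L^2(0,T;X^m)$.

**Theorem 1.** *Let $\omega\subset\mathbb T^d$ be open and nonempty. Put $N=1$ if $d=2$, and $N=4$ if $d=3$. There are $E_1,\dots,E_N\in X$, supported in ω and depending only on ω, with the following properties. Let $T,\varepsilon>0$ and $\kappa\in\mathbb R^d$, assume (V) or (G), and let $U_0\in X^m$.*

*(a) For every $U_1\in X^m$ there is $\alpha\in C_c^\infty((0,T);\mathbb R^N)$ such that the solution of (1) with $U(0)=U_0$ exists in $C([0,T];X^m)$ and satisfies*
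$$\|U(T)-U_1\|_m<\varepsilon .$$
*If $U_1$ ranges over a compact subset of $X^m$, then α can be chosen as a continuous function of $U_1$ with values in a finite-dimensional space.*

*(b) Given $U_1$ and a continuous linear map $\pi:X^m\to\mathbb R^n$, one can in addition achieve $\pi U(T)=\pi U_1$.*

*Both statements remain true if the initial and target velocities have the same nonzero mean.*

Taking $\kappa=0$ and $\tau=\nu$, and discarding the temperature, gives the following.

**Corollary 2 (Agrachev's problem).** *One smooth divergence-free force supported in ω if $d=2$, and four such forces if $d=3$, control the Navier–Stokes system approximately and in finite-dimensional projections, in any time, between any two divergence-free $H^1$ fields with the same mean. The same forces work for every $\nu>0$, and for the Euler system in $H^m$, $m\ge3$.*

The condition on the means cannot be dropped, since a divergence-free force supported in a small ball has zero mean.

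Theorem 1 contains [17, Theorem 1.1]: take $d=2$, $\kappa=(0,1)$ and $U_1=(u_0,\theta_1)$. It also contains [17, Corollary 1.2], because $L^2$ data are regularized by free evolution on $[0,T/2]$. The two control spaces of [17] are replaced by a single scalar input, which is the least possible number. We do not know the least number when $d=3$.

### Method

We study the space $F$ of directions in which the state can be shifted in arbitrarily short time. The proof has three steps.

1. $F$ is preserved by the linearized inviscid flow along suitable loops (Section 3).
2. If $F$ contains the interactions of small "probes" at all positions in one ball, then $F=X$ (Section 4).
3. The actuators contain large flows that carry such probes rigidly (Sections 5 and 6). In the plane the actuator is the initial value of a time-periodic Euler flow, and this loop separates its pieces.

Several ingredients come from earlier work. Lemma 4, and the use of Brouwer's theorem for projections, belong to the Agrachev–Sarychev method [2, 18], here in the small-time form of [12]. Composing maps that are attainable in small time is also the viewpoint of [3]. The scaling in Section 3 is that of Coron's return method [6], and time reversal of a reference flow is used in [17]. Euler flows in which small radial vortices ride on a larger flow appear in [8]; see also the locally radial flows discussed in [9]. The touching-ball argument in Proposition 8 follows Bony [5].

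Beyond standard analysis, we use the classical local Cauchy theory and, for $d=3$, a theorem of Gavrilov stated in Section 6.

## 2. Attainable directions

### The equation and a stability estimate

Let $P$ be the $L^2$ projection onto zero-mean divergence-free fields. For $U=(u,\theta)$ and $V=(v,\vartheta)$ set

$$B(U,V)=\big(P(u\cdot\nabla v),\,u\cdot\nabla\vartheta\big),\qquad B(U)=B(U,U),\qquad Q(U,V)=B(U,V)+B(V,U).$$

Note that $Q(U,V)=0$ when $U$ and $V$ have disjoint supports. We call $U$ *steady* if $B(U)=0$. We write $D(x,r)$ for an open ball and $\mathbf e_i$ for the standard basis vectors.

After subtracting the conserved mean velocity $\bar u\in\mathbb R^d$, system (1) reads

$$U'+B(U)=LU+\mathbf f+\sum_j\alpha_jE_j,\qquad LU=(\nu\Delta u+P(\theta\kappa),\ \tau\Delta\theta)-\bar u\cdot\nabla U. \tag{2}$$

Here $\mathbf f=(f,g)$ is extended by zero for $t>T$. From now on $m$, $L$ and $\mathbf f$ are fixed.

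We use the following classical facts. In both regimes, (2) has a unique maximal solution that is continuous with values in $X^m$ and, in regime (V), locally $L^2$ with values in $X^{m+1}$. It continues as long as its $X^m$ norm stays bounded. On compact intervals of existence it depends continuously, in $X^m$, on the initial state and the control. These facts follow from the energy method; see [19] for (V) and [4, 13] for (G). The temperature equation and the lower-order terms in $L$ do not affect the proofs.

**Lemma 3.** *There are $C>0$ and a nonnegative $\mathcal E\in L^1(0,\infty)$ with the following property. Let $I=[t_0,t_1]$, let α be a smooth control, let $W\in C^1(I;X)$, and put*
$$\mathcal N=W'+B(W)-LW-\sum_j\alpha_jE_j .$$
*Suppose that $U(t_0)\in X^m$ and*
$$\delta:=\exp\Big(C\int_I(1+\|W\|_{C^{m+1}})\,dt\Big)\Big(\|U(t_0)-W(t_0)\|_m^2+\int_I(2\|\mathcal N\|_m+\mathcal E)\,dt\Big)<1 .$$
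*Then the solution $U$ of (2) exists on $I$, and $\|U-W\|_m^2\le\delta$ on $I$.*

*Proof.* The difference $R=U-W$ solves $R'+Q(W,R)+B(R)=LR+\mathbf f-\mathcal N$. The top-order transport term cancels in the $H^m$ energy estimate, so

$$|\langle Q(W,R),R\rangle_m|\le C\|W\|_{C^{m+1}}\|R\|_m^2. \tag{3}$$

In regime (G) we have $|\langle B(R),R\rangle_m|\le C\|R\|_m^3$ and $\langle LR,R\rangle_m\le C\|R\|_m^2$. We take $\mathcal E=\|\mathbf f\|_m^2$.

In regime (V) we have
$$|\langle B(R),R\rangle_m|\le C\|R\|_m^{3/2}\|R\|_{m+1}^{3/2},\qquad |\langle\mathbf f,R\rangle_m|\le C\|\mathbf f\|_{m-1}\|R\|_{m+1}.$$
By Young's inequality the dissipation absorbs the factors $\|R\|_{m+1}$. We take $\mathcal E=C\|\mathbf f\|_{m-1}^2$.

In both regimes, as long as $\|R\|_m\le1$,
$$\frac d{dt}\|R\|_m^2\le C(1+\|W\|_{C^{m+1}})\|R\|_m^2+2\|\mathcal N\|_m+\mathcal E .$$
Grönwall's inequality and the continuation criterion finish the proof. ∎

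### The space $F$

To obtain controls that depend continuously on the target, we carry a parameter in a fixed compact metric space $K$. For approximate controllability alone, $K$ may be a point.

Let $\mathcal Y=C(K;X^m)$, with the supremum norm. The *smooth families*, meaning the elements of $C(K;X)$, are dense in $\mathcal Y$ by Fourier truncation. A *control family* on an open interval $I$ is a continuous map from $K$ to a finite-dimensional subspace of $C_c^\infty(I;\mathbb R^N)$. All estimates below are uniform on $K$.

Call a Lipschitz map $\Psi:\mathcal Y\to\mathcal Y$ **attainable** if the following holds. For all $t_0\ge0$, $U_0\in\mathcal Y$ and $\varepsilon>0$, there are $\sigma\in(0,\varepsilon)$ and a control family on $(t_0,t_0+\sigma)$ such that the solutions with $U(t_0)=U_0$ exist on $[t_0,t_0+\sigma]$ and
$$\|U(t_0+\sigma)-\Psi U_0\|_{\mathcal Y}<\varepsilon .$$

The final states belong to $\mathcal Y$ by continuous dependence. Concatenating controls therefore shows that compositions of attainable maps are attainable. A Lipschitz map that is a pointwise limit of attainable maps is also attainable. Consequently
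$$F=\{V\in X:\ U\mapsto U+cV\text{ is attainable for every }c\in C(K;\mathbb R)\}$$
is a closed linear subspace of $X$.

A *kick* is an approximate realization of an attainable translation. Its duration and its error can be made as small as we wish. Its control is chosen after the current time and the current family of states are known.

**Lemma 4.** *(i) Each $E_j$ belongs to $F$.*

*(ii) If $e_1,\dots,e_n\in F$ and $\sum_iB(e_i)=0$, then each $B(e_i)$ belongs to $F$.*

*Proof.* Let $U_0\in\mathcal Y$, and let $\tilde U_0$ be a smooth family close to it.

(i) Let $\beta\in C^\infty([0,1])$ equal $0$ near $0$ and $1$ near $1$. Apply Lemma 3 with
$$W=\tilde U_0+c\,\beta\Big(\frac{t-t_0}\sigma\Big)E_j,\qquad \alpha_j=\frac c\sigma\,\beta'\Big(\frac{t-t_0}\sigma\Big),$$
the other controls being zero. Both $W$ and $\mathcal N=B(W)-LW$ are bounded independently of σ. As $\sigma\to0$, the final distance to $U_0+cE_j$ is at most $2\|U_0-\tilde U_0\|_{\mathcal Y}+o(1)$.

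(ii) We first show that translation by $-cB(e)$ is attainable whenever $e\in F$ and $c\ge0$. Let λ be large. Kick by $\lambda\sqrt c\,e$, evolve without control on an interval $[t',t'+\lambda^{-2}]$, and kick by $-\lambda\sqrt c\,e$. Give each kick duration and error below $1/\lambda$.

On the free interval, compare the solution with
$$W=\lambda\sqrt c\,e+\tilde U_0-\lambda^2(t-t')\,cB(e).$$
The terms of order $\lambda^2$ in $W'+B(W)$ cancel. So $W$ and $\mathcal N$ are $O(\lambda)$ in every $C^k$ norm, on an interval of length $\lambda^{-2}$. By Lemma 3, the final distance to $U_0-cB(e)$ is at most $2\|U_0-\tilde U_0\|_{\mathcal Y}+o(1)$ as $\lambda\to\infty$.

Under the hypothesis of (ii), translation by $cB(e_i)=-\sum_{j\ne i}cB(e_j)$ is then also attainable for $c\ge0$. For general $c$, write $c=c^+-c^-$. ∎

## 3. The loop principle

**Proposition 5.** *Let $\bar U\in C^\infty([0,S];X)$ satisfy*
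$$\bar U(0)\in F,\qquad \bar U(S)\in F,\qquad G(s):=\bar U'(s)+B(\bar U(s))\in F\quad\text{for all }s. \tag{4}$$
*Let $V\in C^1([0,S];X)$ solve $V'+Q(\bar U,V)=0$. If $V(s_*)\in F$ for some $s_*\in[0,S]$, then $V(0)\in F$.*

*Proof.* Estimate (3) holds for every Sobolev index. Hence the linear equation $V'+Q(\bar U,V)=0$ has a propagator $\Phi(s):V(0)\mapsto V(s)$ that is bounded and invertible on every $X^k$.

Let $H:[0,S]\to F$ be smooth and let $c\in C(K;\mathbb R)$. Define an affine Lipschitz map $\Psi_{cH}:Y(0)\mapsto Y(S)$ on $\mathcal Y$ by solving

$$Y'+Q(\bar U,Y)=L\bar U+cH. \tag{5}$$

**Step 1: $\Psi_{cH}$ is attainable.** Let $U_0\in\mathcal Y$. Choose a smooth family $\tilde U_0$ close to it, and solve (5) with $Y(0)=\tilde U_0$. For a large integer λ put $s_j=jS/\lambda^2$. For $0\le j<\lambda^2$ and $s\in[s_j,s_{j+1}]$ define
$$\Gamma_j(s)=\int_{s_j}^s(\lambda G+cH)\,ds',\qquad W_j(s)=\lambda\bar U(s)+Y(s)-\Gamma_j(s).$$
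Then $\Gamma_j=O(1/\lambda)$ in every $C^k$ norm. Translation by $\Gamma_j(s_{j+1})$ is attainable, because the integrals of $G$ and $H$ lie in the closed subspace $F$.

Let $s$ advance at speed λ with respect to the physical time $t$. By (4) and (5),
$$\partial_tW_j=-\lambda^2B(\bar U)-\lambda Q(\bar U,Y)+\lambda L\bar U .$$
With zero control, the residual of $W_j$ is therefore
$$\mathcal N_j=-\lambda Q(\bar U,\Gamma_j)+B(Y-\Gamma_j)-L(Y-\Gamma_j).$$
It is bounded in $X^m$, uniformly in $j$ and λ.

Now proceed as follows.

1. Kick by $\lambda\bar U(0)$.
2. For $j=0,\dots,\lambda^2-1$, evolve without control for the time $S/\lambda^3$, and then kick by $\Gamma_j(s_{j+1})$.
3. Kick by $-\lambda\bar U(S)$.

Give each of the $\lambda^2+2$ kicks duration and error below $\lambda^{-3}$. The total duration is then $O(1/\lambda)$.

During the $j$-th free interval, compare the solution with $W_j$ by Lemma 3. The kick that follows moves the comparison state from $W_j(s_{j+1})$ to $\lambda\bar U(s_{j+1})+Y(s_{j+1})$, which is where the next comparison starts. While the error is at most $1$, each kick increases its square by at most $3\lambda^{-3}$.

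The free intervals are disjoint and have total length $S/\lambda$. So the integrals of $2\|\mathcal N_j\|_m+\mathcal E$ over them add up to $o(1)$. The exponents in Lemma 3 add up to at most
$$C\int_0^S\|\bar U\|_{C^{m+1}}\,ds+O(1/\lambda).$$
By induction on $j$, the solutions exist throughout, and the squared error at the end of each stage is at most
$$C_*\big(\|U_0-\tilde U_0\|_{\mathcal Y}^2+o(1)\big),$$
provided this number is below $1$. For large λ, the constant $C_*$ depends neither on λ nor on $\tilde U_0$.

The final comparison state is $Y(S)=\Psi_{cH}\tilde U_0$. Choosing first $\tilde U_0$ and then λ proves the claim.

**Step 2: time reversal.** The path $\bar U^-(s)=-\bar U(S-s)$ also satisfies (4). If $Y$ solves (5) with $H=0$, then $Y^-(s)=Y(S-s)$ solves
$$(Y^-)'+Q(\bar U^-,Y^-)=L\bar U^- .$$
Step 1, applied to $\bar U^-$ with $H=0$, therefore shows that $\Psi_0^{-1}$ is attainable.

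By Duhamel's formula, the attainable map $\Psi_0^{-1}\circ\Psi_{cH}$ is the translation by
$$c\int_0^S\Phi(s)^{-1}H(s)\,ds .$$
In particular, the contribution of $L$ has cancelled. Since $c$ is arbitrary, the integral belongs to $F$.

Take $H(s)=\beta(s)V(s_*)$, where β approximates the Dirac mass at $s_*$. Since $F$ is closed, $V(0)=\Phi(s_*)^{-1}V(s_*)\in F$. ∎

Call $e\in F$ a **carrier** if $B(e)\in F$. Every steady element of $F$ is a carrier. Let $\Phi_e(t)$, $t\in\mathbb R$, be the solution group of $V'+Q(e,V)=0$.

**Corollary 6.** *If $e$ is a carrier, then $\Phi_e(t)F=F$ for all $t\in\mathbb R$, and $Q(e,F)\subset F$.*

*Proof.* Apply Proposition 5 to the constant paths $\bar U=e$ and $\bar U=-e$. Then differentiate at $t=0$. ∎

## 4. A local criterion for $F=X$

The dual of $X$ consists of the pairs $z=(v,\zeta)$ of zero-mean distributions with $\operatorname{div}v=0$. Let $Z$ be the annihilator of $F$ in this dual. By the Hahn–Banach theorem, $F$ is the annihilator of $Z$.

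We say that $z$ is **rigid** on an open set if $\nabla v+\nabla v^{\mathsf T}=0$ and $\nabla\zeta=0$ there. On each small ball in that set, $v$ is then a constant plus an antisymmetric linear map, and ζ is constant.

We identify a velocity field $q$ with $(q,0)$ and a temperature $h$ with $(0,h)$. We write $p_a=p(\cdot-a)$ for translates.

A **probe system of radius** $\rho<1/10$ consists of finitely many divergence-free fields $q^j$ and one nonzero, zero-mean temperature $h$. All of them must be smooth and compactly supported in $D(0,\rho)\subset\mathbb R^d$, and

$$\text{the vectors }\widehat{q^j}(k)\text{ span }\{\beta\in\mathbb C^d:\beta\cdot k=0\}\text{ for almost every }k\in\mathbb R^d. \tag{6}$$

The $q^j$ and $h$ are called the probes.

**Proposition 7.** *Suppose that, for some probe system and some point $x_0$,*
$$Q(q^i_a,p_b)\in F\quad\text{for all }i,\text{ all probes }p,\text{ and all }a,b\in D(x_0,4\rho). \tag{7}$$
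*Then every $z\in Z$ is rigid on $D(x_0,\rho)$.*

*Proof.* All relevant supports lie in one Euclidean chart, so we work in $\mathbb R^d$.

We begin with an observation. Let $w$ be a compactly supported vector distribution that annihilates all translates of all the $q^j$. Then $\hat w(k)\cdot\overline{\widehat{q^j}(k)}=0$ for all $j$ and $k$. By (6) and continuity, $\hat w(k)$ is parallel to $k$ for every $k\ne0$. Hence:

(∗) Such a $w$ annihilates every divergence-free test field, and every plane wave $\beta e^{ik\cdot x}$ with $k\neq0$ and $\beta\cdot k=0$.

*Velocity.* Let $z=(v,\zeta)\in Z$ and put $\Lambda=\nabla v+\nabla v^{\mathsf T}$. Fix $a\in D(x_0,2\rho)$. For $b\in D(x_0,4\rho)$, integration by parts gives
$$\langle\Lambda q^i_a,q^j_b\rangle=-\langle z,Q(q^i_a,q^j_b)\rangle=0 .$$
For all other $b\in\mathbb R^d$ the left side vanishes because the supports are disjoint. So (∗) applies to $w=\Lambda q^i_a$.

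Let ψ be a divergence-free test field supported in $D(x_0,\rho)$. We have just shown that
$$\langle\Lambda\psi,q^i_a\rangle=\langle\Lambda q^i_a,\psi\rangle=0\qquad\text{for }a\in D(x_0,2\rho).$$
For all other $a$ the supports are again disjoint. So (∗) also applies to $w=\Lambda\psi$, and gives
$$\langle\Lambda\beta e^{ik\cdot x},\psi\rangle=0$$
for all real β and all real $k\ne0$ with $\beta\cdot k=0$.

Since ψ is arbitrary, $\Lambda\beta e^{ik\cdot x}$ is curl-free on $D(x_0,\rho)$. That is,
$$\operatorname{curl}(\Lambda\beta)+i\,k\wedge\Lambda\beta=0 .$$
The imaginary part shows that $\Lambda\beta$ is parallel to $k$, so $\beta\cdot\Lambda\beta=0$. Every β is orthogonal to some $k\neq0$, and Λ is symmetric. Therefore $\Lambda=0$ on $D(x_0,\rho)$.

*Temperature.* For $a\in D(x_0,2\rho)$ and $b\in D(x_0,4\rho)$,
$$\langle q^i_a\cdot\nabla\zeta,h_b\rangle=-\langle z,Q(q^i_a,h_b)\rangle=0 .$$
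As before, the left side vanishes for all other $b\in\mathbb R^d$. The function $\hat h$ is analytic and not identically zero, so it is nonzero almost everywhere. Hence $q^i_a\cdot\nabla\zeta=0$.

By (6), the values of the $q^i$ span $\mathbb R^d$. Near any point of $D(x_0,\rho)$, some $d$ of the fields $q^i_a$ with $a\in D(x_0,2\rho)$ therefore form a frame. So $\nabla\zeta=0$ on $D(x_0,\rho)$. ∎

**Proposition 8.** *If every $z\in Z$ is rigid on a ball $D_0=D(x_0,\rho)$, then $F=X$.*

*Proof.* We may assume $\rho<1/10$. Put $D_1=D(x_0,\rho/2)$.

**Step 1: carriers that are analytic outside $\overline{D_1}$.** Let $\mathcal G$ be the Green function of the torus, so that $\Delta\mathcal G=\delta_0-(2\pi)^{-d}$. Fix a radial $\psi\in C_c^\infty(D(0,\rho/4))$ with integral $1$. For $y\in D(x_0,\rho/4)$ put
$$e=e^y=P(\mathbf e_1\partial_1\psi_y)=\mathbf e_1\partial_1\psi_y-\nabla(\partial_1^2\mathcal G*\psi_y).$$
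The function $\partial_1^2\mathcal G$ is harmonic away from $0$. By the mean value property,
$$e^y=-\nabla\partial_1^2\mathcal G(\cdot-y)\quad\text{outside }\overline{D_1}. \tag{8}$$
The matrix $\Omega_{ij}=\partial_je_i-\partial_ie_j$ is supported in $D_1$, and $B(e)=P(\Omega e)$.

Both $\mathbf e_1\partial_1\psi_y$ and $\Omega e$ are supported in $D_1$. For each of these two fields, the $i$-th component is odd in $x_i-y_i$ and even in the other variables $x_j-y_j$. Both are therefore orthogonal to constants and to antisymmetric linear fields, and hence are annihilated by $Z$. Thus $e\in F$ and $B(e)\in F$, so $e$ and $-e$ are carriers.

**Step 2: for every $x_*\notin D_0$ and $n\in\mathbb R^d\setminus\{0\}$, some $y$ satisfies $n\cdot e^y(x_*)\ne0$.** Otherwise, by (8) and analyticity, $n\cdot\nabla\partial_1^2\mathcal G$ vanishes on the connected set $\mathbb T^d\setminus\{0\}$. It is then a finite combination of derivatives of $\delta_0$, so its Fourier coefficients are polynomial in $k$. It follows that $|k|^2$ divides the polynomial $(n\cdot k)k_1^2$. This is impossible, since $|k|^2$ is irreducible over $\mathbb R$.

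**Step 3: the dual flow.** Let $e=\pm e^y$, let Ω be its matrix as in Step 1, and let $\varphi_t$ be its flow on $\mathbb T^d$. For $z=(v,\zeta)\in Z$, define $z(t)=(v(t),\zeta(t))$ by
$$\langle z(t),V\rangle=\langle z,\Phi_e(-t)V\rangle .$$
By Corollary 6, $z(t)\in Z$. Also $\langle z'(t),V\rangle=\langle z(t),Q(e,V)\rangle$. After integration by parts, this reads
$$\partial_tv+e\cdot\nabla v-v\cdot\nabla e=-P(\Omega v),\qquad \partial_t\zeta+e\cdot\nabla\zeta=0. \tag{9}$$

Since $z(t)\in Z$, on $D_0$ we have $v(t)=\sum_la_l(t)r_l$. Here the $r_l$ form a basis of the infinitesimal rigid motions, and the $a_l$ are continuous. Put $w_l=-P(\Omega r_l)$. These fields are smooth. Outside $\overline{D_1}$ they are divergence-free and curl-free, hence analytic.

The left sides in (9) are Lie derivatives along $\partial_t+e$. Writing $\varphi_t^*w=(d\varphi_t)^{-1}\,w\circ\varphi_t$, we obtain
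$$v=\varphi_t^*v(t)-\sum_l\int_0^ta_l(s)\,\varphi_s^*w_l\,ds,\qquad \zeta=\zeta(t)\circ\varphi_t. \tag{10}$$

**Step 4: propagation.** Let $\mathcal U\supset D_0$ be the largest open set on which all elements of $Z$ are rigid. Suppose that $\mathcal U\ne\mathbb T^d$. Lift to $\mathbb R^d$, and let $x_*$ be a point outside $\mathcal U$ nearest to $x_0$.

By Step 2 we can choose $e=\pm e^y$ with $(x_0-x_*)\cdot e(x_*)>0$. For small $t>0$ the point $\varphi_t(x_*)$ is closer to $x_0$ than $x_*$ is, so it lies in $\mathcal U$. Fix a small $t>0$ and a small ball $D_*$ centered at $x_*$ such that
$$\varphi_t(D_*)\subset\mathcal U,\qquad \varphi_s(\overline{D_*})\cap\overline{D_1}=\emptyset\quad\text{for }0\le s\le t .$$
These choices do not depend on $z$.

By (8), $\varphi_s(x)$ and $\varphi_s^*w_l(x)$ are jointly analytic in $(s,x)$ near $[0,t]\times\overline{D_*}$. By compactness they extend holomorphically in $x$ to a neighborhood that does not depend on $s$. So the integrals in (10) are analytic on $D_*$. Moreover, $z(t)\in Z$ is rigid on $\varphi_t(D_*)$, and hence analytic there.

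By (10), $v$ and ζ are therefore analytic on $D_*$. The functions $\nabla v+\nabla v^{\mathsf T}$ and $\nabla\zeta$ vanish on the nonempty open set $D_*\cap\mathcal U$, so they vanish on $D_*$. This holds for every $z\in Z$. Hence $x_*\in\mathcal U$, a contradiction.

Thus every $z\in Z$ is rigid on $\mathbb T^d$. Then $\Delta v=\operatorname{div}(\nabla v+\nabla v^{\mathsf T})=0$ and $\nabla\zeta=0$. Since the means vanish, $z=0$. So $Z=\{0\}$ and $F=X$. ∎

It remains to construct actuators for which (7) holds. We place the origin in ω. Fix a radial $\chi\in C_c^\infty(D(0,1))$ that equals $1$ on $D(0,1/2)$.

## 5. One actuator in dimension two

### The actuator

Choose $\ell<1/10$ with $D(0,4\ell)\subset\omega$. Put
$$r=\ell/50,\qquad \rho=r/200,\qquad x^\perp=(-x_2,x_1),\qquad \gamma(t)=\ell(\cos t,\sin t).$$
Define three vortices and one temperature profile:
$$A=\chi\Big(\frac x{4\ell}\Big)x^\perp,\qquad M=\chi\Big(\frac xr\Big)x^\perp,\qquad q=\chi\Big(\frac x\rho\Big)x^\perp,\qquad h=\Delta\Big[\chi\Big(\frac x\rho\Big)\Big].$$
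The pair $(q,h)$ is a probe system, because the analytic function $\hat q$ is nonzero almost everywhere. Set
$$w(t)=M_{\gamma(t)}+q_{\gamma(t+1/5)}+h_{\gamma(t+3/5)} .$$
The actuator is $E_1=A+w(0)$, that is,
$$\boxed{\ \xi_1=A+M_{\gamma(0)}+q_{\gamma(1/5)},\qquad \eta_1=h_{\gamma(3/5)}.\ }$$

Call any translate of $M$, $q$ or $h$ a *piece*. We use three elementary facts.

**(F1)** $A$ and all pieces are steady. Indeed, for a radial vortex $u$, the field $u\cdot\nabla u$ is radial, and so is the gradient of a compactly supported function. Hence any linear combination of pieces with disjoint supports is steady.

**(F2)** Let $p\in\{M,q,h\}$. Suppose that $e\in X$ equals $((x-c)^\perp,0)$ near the support of $p_a$, for some point $c$. Then
$$Q(e,p_a)=-\big((a-c)^\perp\cdot\nabla_a\big)p_a .$$
To see this, write $(x-c)^\perp=(x-a)^\perp+(a-c)^\perp$. The constant part gives the right side. The other part contributes zero if $p=h$, and a radial gradient if $p$ is a vortex.

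So $t\mapsto p_{a(t)}$ solves $V'+Q(e,V)=0$ when $a(t)$ rotates about $c$ with unit angular speed, as long as the assumption on the support holds.

**(F3)** If two angles differ by at least $1/10$ modulo $2\pi$, then pieces centered at the corresponding points of γ have disjoint supports. This is because $2\ell\sin(1/20)>2r$.

### Step 1: a periodic orbit separates the actuator

By (F1) and (F3), $B(w(t))=0$. Differentiating gives $Q(w,w')=0$. Since $A=x^\perp$ on $D(0,2\ell)$, fact (F2) gives
$$w'+Q(A,w)=0,\qquad w''+Q(A,w')=0 .$$
Therefore $\bar U(t)=A+w(t)$ solves $\bar U'+B(\bar U)=0$, and $\bar U(0)=\bar U(2\pi)=E_1\in F$. So Proposition 5 applies to $\bar U$ on $[0,2\pi]$.

Let $\sigma\in[1,2\pi-1]\cup\{2\pi\}$. Then $Q(w(t),w(t-\sigma))=0$. This follows from (F3) when $\sigma\ne2\pi$, and from $B(w)=0$ when $\sigma=2\pi$. Define
$$V_\sigma(t)=A+(t-\sigma)w'(t)+w(t-\sigma).$$
The identities above give
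$$Q(\bar U,V_\sigma)=-w'(t)-(t-\sigma)w''(t)-w'(t-\sigma)=-V_\sigma'(t).$$
Moreover, $V_\sigma(\sigma)=E_1\in F$. Proposition 5 yields
$$V_\sigma(0)=A-\sigma w'(0)+w(-\sigma)\in F .$$

Taking $\sigma=2\pi$ shows that $w'(0)\in F$. The other values of σ then give $A+w(-\sigma)\in F$. Subtracting $E_1$, we obtain

$$w(t)-w(0)\in F\qquad\text{for }1\le t\le2\pi-1. \tag{11}$$

### Step 2: the vortex $M$ moves the probes off the circle

Let $|\mu-3|\le1/400$ and $c=\gamma(\mu)$. By (11), (F1) and (F3),
$$e=w(\mu)-w(0)$$
is a steady element of $F$, hence a carrier. It equals $((x-c)^\perp,0)$ on $D(c,r/2)$. Its pieces sit at the angles $\mu+\{0,\tfrac15,\tfrac35\}$ and $\{0,\tfrac15,\tfrac35\}$.

Given $\varrho\in[0,r/4]$, choose $\delta\in[0,1/10]$ with $|\gamma(\mu+\delta)-c|=\varrho$. Let $(p,o)$ be either $(q,\frac15)$ or $(h,\frac35)$. By (11),
$$V=w(\mu+\delta-o)-w(5)\in F .$$

Write $V=p_{\gamma(\mu+\delta)}+V^\flat$. The pieces of $V^\flat$ sit at the angles $5+\{0,\frac15,\frac35\}$, together with
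$$\mu+\delta+\{-\tfrac15,\tfrac25\}\ \text{ if }p=q,\qquad\qquad \mu+\delta+\{-\tfrac35,-\tfrac25\}\ \text{ if }p=h .$$
Each of these angles differs by at least $1/10$ from every angle of $e$. So $Q(e,V^\flat)=0$ by (F3).

Since $\varrho+\rho<r/2$, fact (F2) and Corollary 6 give
$$\Phi_e(t)V=p_{a(t)}+V^\flat\in F,$$
where $a(t)$ runs around the whole circle $|a-c|=\varrho$. Differentiating in $t$, we get
$$\big((a-\gamma(\mu))^\perp\cdot\nabla_a\big)p_a\in F\qquad\text{whenever }|a-\gamma(\mu)|\le r/4. \tag{12}$$

Put $x_0=\gamma(3)$. For the values of μ under consideration, $|\gamma(\mu)-x_0|\le r/8$. So (12) holds for all these μ and all $a\in D(x_0,r/8)=D(x_0,25\rho)$.

The points $\gamma(\mu)$ are not collinear, so the vectors $(a-\gamma(\mu))^\perp$ span $\mathbb R^2$. Hence both partial derivatives of $a\mapsto p_a$ belong to $F$. Integrating gives
$$p_a-p_{a'}\in F\qquad\text{for }p\in\{q,h\}\text{ and }a,a'\in D(x_0,25\rho). \tag{13}$$

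### Step 3: isolating one interaction

Let $a,b\in D(x_0,4\rho)$, and put $a'=x_0+10\rho\,\mathbf e_1$ and $b'=x_0-10\rho\,\mathbf e_1$. By (13) and (F1), $q_a-q_{a'}$ is a steady element of $F$. For $p\in\{q,h\}$, Corollary 6 gives
$$Q(q_a,p_b)=Q(q_a-q_{a'},\,p_b-p_{b'})\in F,$$
where the equality holds because the other three pairs have disjoint supports.

This is (7). By Propositions 7 and 8, **$F=X$ when $d=2$.**

## 6. Four actuators in dimension three

We use the following published result.

**Theorem (Gavrilov [11]).** *There is a nonzero divergence-free field $q\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ such that $q\cdot\nabla q$ is a gradient.*

The pressure is constant outside any ball that contains the support. So sufficiently small rescaled copies of $q$, and their images under isometries, are steady on $\mathbb T^3$.

Choose $\ell<1/10$ with $D(0,\ell)\subset\omega$, and put $\rho=\ell/2000$.

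### Three carriers

For $n\in\mathbb R^3$ let
$$A_n=\tfrac12\operatorname{curl}\big(\chi(x/\ell)\,n\times x\big).$$
This field is linear in $n$ and equals $n$ on $D(0,\ell/2)$. It satisfies $A_{Rn}(Rx)=RA_n(x)$ for $R\in SO(3)$. Put
$$E_i=(A_{\mathbf e_i},0),\qquad i=1,2,3 .$$

The sum $\sum_iA_{\mathbf e_i}\cdot\nabla A_{\mathbf e_i}$ does not depend on the choice of orthonormal basis. It is therefore equivariant under all rotations, hence radial, hence the gradient of a compactly supported function. So $\sum_{i=1}^3B(E_i)=0$. By Lemma 4, $E_1,E_2,E_3$ are carriers.

If $V\in X$ is supported in $D(0,\ell/2)$, then $Q(E_i,V)=\partial_iV$. Hence
$$\Phi_{E_i}(t)V=V(\cdot-t\mathbf e_i)\quad\text{as long as the support stays in }D(0,\ell/2). \tag{14}$$

### The fourth actuator

Let $q^1$ be a Gavrilov flow supported in $D(0,\rho)$. Choose $k_0\neq0$ with $\widehat{q^1}(k_0)\ne0$. The stabilizer of $k_0$ in $O(3)$ is a copy of $O(2)$, and it has no invariant complex line in $\{\beta\in\mathbb C^3:\beta\cdot k_0=0\}$. So it contains an $R$ for which $\widehat{q^1}(k_0)$ and $R\,\widehat{q^1}(k_0)$ are linearly independent.

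Put $q^2=Rq^1(R^{-1}\cdot)$. The analytic function $\widehat{q^1}\times\widehat{q^2}$ is nonzero at $k_0$, hence almost everywhere. With $h=\Delta[\chi(x/\rho)]$, the triple $(q^1,q^2,h)$ is a probe system.

Let $(p^1,\dots,p^5)=(q^1,q^1,q^2,q^2,h)$ and $y_i=12\cdot2^i\rho\,\mathbf e_1$. Define
$$E_4=\sum_{i=1}^5p^i_{y_i}.$$
The summands are steady and have disjoint supports, so $E_4$ is steady. Its support lies in $D(0,385\rho)$, while $\ell/2=1000\rho$.

Apply (14) and Corollary 6 in the three coordinate directions in turn. This shows that every translate $(E_4)_a$ with $|a|\le400\rho$ belongs to $F$. Being steady, each of these translates is a carrier.

Let $i\ne j$ and $a,b\in D(0,4\rho)$. By Corollary 6,
$$Q\big((E_4)_{a-y_i},(E_4)_{b-y_j}\big)=\sum_{k,l}Q\big(p^k_{a+y_k-y_i},\,p^l_{b+y_l-y_j}\big)\in F .$$
In the term with indices $(k,l)$, the two centers are more than $4\rho$ apart unless $2^k-2^l=2^i-2^j$. Since $i\neq j$, this equality forces $(k,l)=(i,j)$. Hence
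$$Q(p^i_a,p^j_b)\in F\qquad\text{for }i\neq j .$$

Each velocity probe occurs twice in the list, so this gives (7) with $x_0=0$. By Propositions 7 and 8, **$F=X$ when $d=3$.**

**Remark.** Gavrilov's theorem serves only to reduce the number of actuators. One may replace $E_4$ by the four actuators $h$ and $q^i=\chi(x/\rho)\,\mathbf e_i\times x$, $i=1,2,3$. These form a probe system, and their small translates lie in $F$ by (14). The symmetry argument above gives $\sum_iB(q^i_a)=0$, so the $q^i_a$ are carriers and (7) follows. This gives seven actuators in closed form, or six for the Navier–Stokes system.

## 7. Proof of Theorem 1

**(a)** Let $K\subset X^m$ be the compact set of targets, and let $U_*\in\mathcal Y$ be the inclusion map. We regard $U_0$ as a constant family.

We have shown that $F=X$. Finite sums $\sum_jc_jV_j$, with $c_j\in C(K;\mathbb R)$ and $V_j\in X$, are dense in $\mathcal Y$. So every translation of $\mathcal Y$ is attainable. Starting from any family at any time, we can therefore get arbitrarily close to $U_*$ in an arbitrarily short time.

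It remains to arrive exactly at time $T$. Put $\varepsilon'=\min(\varepsilon,1)/5$, and choose a smooth family $\tilde U_*$ within $\varepsilon'$ of $U_*$. Apply Lemma 3 with the time-independent comparison state $W=\tilde U_*$. Since $\mathcal E$ is integrable, there is $\sigma_0>0$, independent of the starting time, with the following property. Uncontrolled solutions that start within $\varepsilon'$ of $U_*$ exist for the time $\sigma_0$ and stay within $4\varepsilon'<\varepsilon$ of $U_*$.

Now alternate two operations:

1. Steer to within $\varepsilon'$ of $U_*$, finishing strictly before $T$.
2. Evolve without control for the time $\sigma_0$, or until $T$ if that comes first.

After at most $\lceil T/\sigma_0\rceil$ rounds we reach time $T$ within ε of $U_*$. The concatenated controls form a control family on $(0,T)$. This proves (a).

**(b)** We may assume that π is onto. Let $\iota:\mathbb R^n\to X^m$ be a linear right inverse. Choose $\delta>0$ with $\|\iota\|\delta<\varepsilon/2$, and then $\varepsilon_1\in(0,\varepsilon/2)$ with $\|\pi\|\varepsilon_1\le\delta$.

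Apply (a) with accuracy $\varepsilon_1$ to the compact set $\{U_1+\iota y:|y|\le\delta\}$. The final states $U^y(T)$ depend continuously on $y$. The map
$$y\longmapsto y-\pi\big(U^y(T)-U_1\big)=\pi\big(U_1+\iota y-U^y(T)\big)$$
sends the ball $\{|y|\le\delta\}$ into itself. By Brouwer's theorem it has a fixed point $y$. For this $y$,
$$\pi U^y(T)=\pi U_1,\qquad \|U^y(T)-U_1\|_m\le\|\iota\|\delta+\varepsilon_1<\varepsilon .$$

A common nonzero mean velocity was included in (2) from the start. The actuators of Sections 5 and 6 were defined in terms of ω alone. This completes the proof. ∎
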